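\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[text={144mm,220mm},centering]{geometry}
\makeatletter
\def\subsection{\@startsection{subsection}{2}{\z@}{.5\linespacing\@plus.7\linespacing}{.3\linespacing}{\normalfont\bfseries}}
\makeatother
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OQ}{\overline{\Q}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
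\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tors}{\operatorname{tors}}

\begin{document}
\title{Polynomially Bounding Torsion Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if an elliptic curve over a number field of degree $d$ has a rational point of prime order $p$, then $p=O_\epsilon(d^{12/7+\epsilon})$. The bound previously available, due to Oesterl\'e, is exponential in $d$. We argue by estimating, from above and from below, the N\'eron--Tate height of the sum of the conjugates of a point of $X_1(p)$. Along the way we bound the intersection number of a curve in $X_1(p)\times X_1(p)$ with the diagonal.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Notation and terminology}
\noindent For $d\in\Z^+$, let $P(d)$ be the largest prime that is the order of a rational point on an elliptic curve over a number field of degree at most $d$.

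Throughout, $p$ is a large prime, $\Gamma=\Gamma_1(p)$, $X=X_1(p)$ and $J=J_1(p)$. We write $\omega$ for the Hodge bundle on $X$, which has degree $(p^2-1)/24$, and $\Delta\subset X\times X$ for the diagonal. The Hecke operators are $T_n$, and the diamond operators are $[a]$ for $a\in(\Z/p\Z)^\times/\{\pm1\}$. The letter $\epsilon$ denotes an arbitrarily small positive number, which may change from line to line. Implied constants are effective and depend at most on $\epsilon$. We fix a smooth function $\chi\colon\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.

\subsection{Torsion primes: a motivating result}
\noindent Building on work of Mazur and Kamienny, Merel \cite{Me96} proved that $P(d)$ is finite. His bound was sharpened as follows.

\begin{thm}[Oesterl\'e; see \cite{DKSS23}]\label{OESTERLE}
For all $d\in\Z^+$ we have $P(d)\le(1+3^{d/2})^2$.
\end{thm}
\noindent Parent \cite{Pa99} gave exponential bounds for prime powers, and Yap \cite{Ya26} has recently given a new proof that $P(d)$ is finite. These arguments begin by forcing bad reduction at a small prime $\ell$. As a residue field at $\ell$ may have $\ell^d$ elements, this step already requires $p$ to be exponentially large in $d$.

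\subsection{Torsion primes: expectations and first examples}
\noindent The true order of $P(d)$ should be far smaller.

\begin{example}\label{CMEX}
If $p\equiv1\pmod4$, the curve $y^2=x^3-x$ has a $p$-isogeny over $\Q(i)$, and hence a point of order $p$ in degree at most $2(p-1)$. Thus $P(d)\gg d$.
\end{example}
\noindent It is conjectured that $\#E(F)[\tors]$ is bounded by a polynomial in $d=[F:\Q]$; see \cite{CCS13}. This is known in restricted families. For CM curves the upper order is a constant times $d\log\log d$ \cite{CP17}. Hindry--Silverman \cite{HS99} gave the bound $O(d\log d)$ for curves with everywhere good reduction. Clark--Pollack \cite{CP18}, Genao \cite{Ge24} and Bourdon--Genao \cite{BG24} obtained polynomial bounds after restricting the field of the $j$-invariant or the isogeny class. The typical boundedness theorems for elliptic curves of Clark--Milosevic--Pollack \cite{CMP18} carry restrictions of the same kind. For the family of all elliptic curves we know of no subexponential bound on $P(d)$ in the literature.

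\subsection{Torsion primes: main results}
\noindent Our main theorem places no condition on the curve or on the field.

\begin{thm}\label{MAIN}
For every $\epsilon>0$ there is an effective constant $C_\epsilon$ such that
\[ P(d)\le C_\epsilon\, d^{12/7+\epsilon}\qquad\text{for all } d\in\Z^+. \]
Equivalently, every noncuspidal closed point of $X_1(p)_{/\Q}$ has degree $\gg p^{7/12-\epsilon}$.
\end{thm}
\noindent To get an exponent below $2$ we need the following geometric statement.

\begin{thm}\label{DIAG}
Let $C\subset(X\times X)_{/\C}$ be an irreducible curve of bidegree $(a,b)$. Then
\[ C\cdot\Delta\ll p^{4/3+\epsilon}(a+b). \]
\end{thm}

\begin{remark}
The $j$-function gives Theorem \ref{DIAG} with $p^2$ in place of $p^{4/3}$. An argument that uses only the length of the shortest closed geodesic of $\Gamma\backslash\HH$ cannot be expected to go below $p^{3/2}$, and that would stop our method at the exponent $2$ in Theorem \ref{MAIN}.
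\end{remark}

\begin{remark}
Theorem \ref{MAIN} falls short of the full conjecture in two ways. We treat points of prime order only, and the exponent suggested by Example \ref{CMEX} is $1$.
\end{remark}

\subsection{The plan of the paper}
\noindent In \S2 we prove Theorem \ref{DIAG}. We use the plurisubharmonic function of Hwang--To \cite{HT12}, which Bakker--Tsimerman applied to modular curves in \cite{BT16}; our treatment of the cusps is influenced by \cite{BT18}. We use it on tubes that overlap, and we count the overlaps.

In \S3 we suppose that $X$ has a noncuspidal point $x$ of degree $d\le p^{3/5}$, and we express N\'eron--Tate pairings through intersection numbers, in the manner of Mumford's gap principle. The closest antecedent is work of Parent \cite{Pa18}, who combined that principle with the winding quotient to bound heights of quadratic points on $X_0(p)$. We also show that $x$ has height $h\gg p^2/d$, by a relative of Runge's method (compare \cite{BP11}).

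In \S4 we bound the intersections of $x$ with Hecke translates of its conjugates. The main tool is an interpolation determinant \cite{La94} on a product of two elliptic curves, in the tradition of Masser--W\"ustholz \cite{MW90}.

In \S5 we study the sum $D$ of the conjugates of $x$. Up to factors $p^\epsilon$, we show that
\[ \min\Bigl(1,\frac{p^{1/2}}{d}\Bigr)\ll\frac{\langle D,D\rangle}{dh}\ll\frac{d}{p^{2/3}}+\frac1{p^{1/6}}, \]
which proves Theorem \ref{MAIN}. The lower bound applies Siegel's lemma to forms vanishing along $\Delta$, an idea taken from the Vojta--Bombieri proof of the Mordell conjecture \cite{Bo90}. The upper bound combines Kato's theorem \cite{Ka04} with a mollifier. Analytic estimates for $L$-values were brought into this subject by VanderKam \cite{Va00}.

\section{Curves on the square of $X_1(p)$}
\noindent In this section we work over $\C$. Put $R=c_0p^{2/3}$, where $c_0>0$ is a small absolute constant.

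\subsection{Cusps and families}
\noindent For $z\in\HH$ choose $g_z\in\SL_2(\R)$ with $g_zi=z$. For $v\in\R^2$ put $|v|_z=|g_z^{-1}v|$, so that $|\det(v,v')|\le|v|_z|v'|_z$. A primitive vector $v=(v_1,v_2)\in\Z^2$ represents a cusp. It has \emph{type $\infty$} (width $1$) if $p\mid v_2$, and \emph{type $0$} (width $p$) otherwise. Put $Y_v(z)=|v|_z^{-2}$ in the first case and $Y_v(z)=p^{-1}|v|_z^{-2}$ in the second, and let $Y(z)=\max_vY_v(z)$. Then $Y(z)\gg1/p$, and for $v\ne\pm v'$ we have
\begin{equation}\label{HORO}
Y_v(z)Y_{v'}(z)\le\begin{cases}p^{-2}&\text{if $v,v'$ have the same type},\\ p^{-1}&\text{otherwise.}\end{cases}
\end{equation}

Fix $z,w\in\HH$ and put $\beta=p\min(Y(z),Y(w),1)$, so $\beta\gg1$. For $\xi\in M_2(\R)$ let $\|\xi\|$ be the Frobenius norm of $g_z^{-1}\xi g_w$. Then $2|\det\xi|\le\|\xi\|^2$, and $M_2(\Z)$ has covolume $1$.

A \emph{family} is a nonempty set $\FF=\{\gamma\in\Gamma\mid\gamma v=v'\}$ with $v,v'$ primitive. Put $Y_1=Y_{v'}(z)$ and $Y_2=Y_v(w)$. Choose a coordinate on $\HH$ in which the stabilizer of $v'$ is generated by translation by $1$. Then $z=x_1+iY_1$, and the points $\gamma w$ for $\gamma\in\FF$ are the $x_2+n+iY_2$ with $n\in\Z$. We attach to $\FF$ the quantities
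\[ q_j=e^{2\pi i(x_j+iY_j)},\qquad \tau=(1-|q_1|^2)(1-|q_2|^2)\asymp\min(Y_1,1)\min(Y_2,1). \]

\subsection{Two counting lemmas}

\begin{lemma}\label{FAMILIES}
For fixed $c>0$, there are $O_c(\beta)$ families with $\tau\ge cR^{-2}$.
\end{lemma}
\begin{proof}
The map $z\mapsto-1/(pz)$ normalizes $\Gamma$ and exchanges the two types, so we may suppose that $v,v'$ have type $\infty$. One of $Y_1,Y_2$ is $\gg1/R$, and by symmetry we may suppose that it is $Y_2$. By \eqref{HORO} this determines $v$ up to sign; fix $v$. Put $Y_*=\min(Y_2,1)$. The possible $v'$ are congruent modulo $p$ and satisfy $|v'|_z\ll RY_*^{1/2}$.

Suppose there are at least two. Their differences have the form $pu$ with $u\in\Z^2$ and $|u|_z\ll RY_*^{1/2}/p=o(1)$, so all these $u$ are multiples of one primitive vector $u_0$. The $v'$ are primitive and congruent modulo $p$, so they are not all multiples of $u_0$. Hence $|u_0|_z\gg1/(RY_*^{1/2})$, and the number of $v'$ is $O(R^2Y_*/p)$. Moreover $Y(z)\ge p^{-1}|u_0|_z^{-2}\gg p/R^2$ and $Y(w)\ge Y_*$. Thus $\beta\gg\min(pY_*,p^2/R^2)\gg R^2Y_*/p$.
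\end{proof}

\begin{lemma}\label{ISOLATED}
Suppose $Y(z),Y(w)\le2$. Let $\mathcal S\subset\Gamma$ be a set of matrices of norm at most $2R$ such that $\det(\gamma-\gamma')\ne0$ for all distinct $\gamma,\gamma'\in\mathcal S$. Then $\#\mathcal S\ll p^\epsilon\beta$.
\end{lemma}
\begin{proof}
The differences $\gamma-\gamma'$ lie in the lattice $\Lambda$ of integer matrices congruent to $\left(\begin{smallmatrix}0&*\\0&0\end{smallmatrix}\right)$ modulo $p$, which has covolume $p^3$. Let $\Lambda'$ be the intersection of $\Lambda$ with the span of the differences, and let $r$ be its rank. The covolume of $\Lambda'$ is at most $(4R)^r$, so $r\le3$. A line meets $\mathcal S$ in at most two points, since otherwise $\det$ is constant on it and the differences are singular. So we may assume $r\in\{2,3\}$.

\medskip\noindent Case 1: The quadratic form $\det$ is nondegenerate on $\Lambda'$. If $r=3$, then $\Lambda'$ is the kernel of a primitive functional $\xi\mapsto\tr(\lambda^{\rm adj}\xi)$ on $\Lambda$, where $p\lambda\in M_2(\Z)$ and $\det\lambda\ne0$. Its covolume is then $p^3\|\lambda\|\ge p^2>(4R)^3$, which is impossible.

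So $r=2$. As $Y(z),Y(w)\le2$, nonzero integer matrices have norm $\gg1/p$. In a reduced basis of $\Lambda'$, the equation $\det\gamma=1$ becomes an integral conic with nondegenerate quadratic part, and the coefficients and relevant solutions are of size $p^{O(1)}$. Completing the square gives an equation $u^2-\delta u'^2=n$ with $\delta\ne0$. If $n\ne0$ it has $O(p^\epsilon)$ such solutions \cite[Lemma 3.5]{VW95}. If $n=0$ the solutions lie on two lines.

\medskip\noindent Case 2: The form $\det$ is degenerate on $\Lambda'$. Its radical is generated by a matrix $\xi_0$ of rank one, say $\xi_0u=t\det(v,u)v'$ with $v,v'$ primitive and $t\in\Z$. For $\xi\in\Lambda'$ we then have $\xi v=av'$ and $\xi^{\rm adj}v'=bv$, with $a,b\in\Z$ and $ab=\det\xi$.

If $v,v'$ both have type $\infty$, then $p\mid a$ and $p\mid b$. If both have type $0$, then $\xi\equiv0\pmod p$. Either way $p^2\mid\det\xi$, which is impossible when $\xi$ is a nonzero difference. Replacing $\gamma$ by $\gamma^{-1}$ and exchanging $z$ with $w$ if necessary, we may assume that $v$ has type $\infty$ and $v'$ has type $0$. Then $p\mid a$ and $p\mid t$.

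Put $\rho=|v|_w/|v'|_z$. The map $\xi\mapsto(a/\rho,b\rho)$ embeds $\Lambda'/\Z\xi_0$ isometrically in $\R^2$. A nonzero difference has $p\le|a|\le4R\rho$ and $1\le|b|\le4R/\rho$. Hence $p/R\ll\rho\ll R$, and
\[ \#\mathcal S\ll\min(R\rho/p,R/\rho)\le Rp^{-1/2}. \]
The covolume of $\Lambda'/\Z\xi_0$ is at least $p$ if $r=3$ and at least $p^{1/2}$ if $r=2$. Therefore $p|v|_w|v'|_z\le\|\xi_0\|\ll R^3/p\ll p$. It follows that $|v|_w^2\ll R$ and $|v'|_z^2\ll R/p$, so $Y(z),Y(w)\gg1/R$. Thus $\beta\gg p/R\gg Rp^{-1/2}$.
\end{proof}

\subsection{The proof of Theorem \ref{DIAG}}
\noindent Step 1: On a product of two hyperbolic planes let $t=\cosh^{-2}(r/2)$, where $r$ is the distance between the two coordinates. In the half plane and disc models,
\[ t=\frac{4\,\mathrm{Im}\,z\ \mathrm{Im}\,w}{|z-\bar w|^2},\qquad t=\frac{(1-|q_1|^2)(1-|q_2|^2)}{|1-q_1\bar q_2|^2}. \]
Also $t(z,\gamma w)=4/(2+\|\gamma\|^2)$. We normalize the metric on the disc to be $|dq|^2/(1-|q|^2)^2$. Put $\ell=-\log t$. In a suitable orthonormal frame, the Levi form of $\ell$ is $\operatorname{diag}(1+t,1-t)$, and $\partial\ell\otimes\bar\partial\ell$ is $\operatorname{diag}(2(1-t),0)$. The function
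\[ f=\log\frac{1-\sqrt t}{1+\sqrt t} \]
has $df/d\ell=\sqrt t/(1-t)$, and it follows that $f$ is plurisubharmonic. It has a logarithmic pole along the diagonal.

Put $\varphi=\chi(R^2t)f$. This function is supported on $t\ge R^{-2}$, and its Levi form is at least $-O(1/R)$ times the metric. Outside a fixed neighborhood of the diagonal, $\varphi$ and its first two derivatives are $O(\sqrt t)$.

\medskip\noindent Step 2: Let $\Omega$ be the product metric on $\HH^2$. For a family $\FF$, let $\Omega_\FF$ be the product metric on the bidisc with coordinates $q_1,q_2$. Then $\Omega_\FF\le\Omega$, and $\Omega_\FF\asymp\Omega$ where $Y_1,Y_2\le2$. Call $\FF$ \emph{active} if $\tau\ge c_1R^{-2}$, where $c_1$ is a small constant. With $s=1-1/\log p$ and a large constant $C_1$, put
\[ \psi=-C_1(\log p)^2\,\chi(2R^2\tau/c_1)\,\tau^{s/2}. \]
The Levi form of $-\log\tau$ is $\Omega_\FF$, and $|\partial\log\tau|^2\le2$. So the Levi form of $-\tau^{s/2}$ is at least $\frac s2(1-s)\tau^{s/2}\Omega_\FF$. For an active family, the Levi form of $\psi$ is therefore
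\begin{equation}\label{GAIN}
\gg C_1\sqrt\tau\,(\log p)\,\Omega_\FF.
\end{equation}
For an inactive family it is at least $-O((\log p)^2/R)\,\Omega$, and it vanishes if $\tau<c_1R^{-2}/2$.

\medskip\noindent Step 3: Put $\theta(y,y')=(1-\chi(y))(1-\chi(y'))$ and
\[ U(z,w)=\theta(Y(z),Y(w))\sum_{\gamma\in\Gamma}\varphi(z,\gamma w)+\sum_{\FF}\Bigl((1-\theta(Y_1,Y_2))\,\varphi(q_1,q_2)+\psi\Bigr). \]
The sums are locally finite and $\Gamma\times\Gamma$-invariant. When $Y(z)$ is large the first term vanishes, and by \eqref{HORO} only families attached to the cusp near $z$ contribute. The same holds for $w$. Near a point with $z=\gamma w$, the singular terms have coefficients $\theta$ and $1-\theta$. So $U$ is a function on $X\times X$ that is smooth off $\Delta$ and differs locally from $\log|e|^2$ by a smooth function, where $e$ is a local equation of $\Delta$.

\medskip\noindent Step 4: We claim that off $\Delta$ the Levi form of $U$ is at least $-O(p^\epsilon\beta/R)\,\Omega$. Apart from $\psi$, negative contributions arise in three ways.
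\begin{itemize}
\item[(i)] The term $(1-\theta)\varphi(q_1,q_2)$ occurs only if $\max(Y_1,Y_2)\ge1$. Then $t(q_1,q_2)\asymp\tau$, so only active families occur, and each loses $O(\sqrt\tau)\,\Omega_\FF$.
\item[(ii)] Derivatives of $\theta(Y(z),Y(w))$ occur only if $Y(z),Y(w)\le2$ and, say, $Y(z)\ge1$. Every $\gamma$ then lies in a family with $Y_1=Y(z)$, and this family is active if $\gamma$ contributes. The sum of $\sqrt t$ over its contributing members is $O(\sqrt\tau\log p)$.
\item[(iii)] If $Y(z),Y(w)\le2$, each $\gamma$ with $t(z,\gamma w)\ge R^{-2}$ loses $O(1/R)\,\Omega$. An active family contains $O(R\sqrt\tau)$ such $\gamma$.
\end{itemize}
Near the diagonal, the singular terms in (i) and (ii) are to be taken together. There the nonconstant factor $1-\theta$ multiplies $\varphi(q_1,q_2)-\varphi(z,\gamma w)$, which has bounded derivatives, and $\tau\asymp1$.

For $C_1$ large, \eqref{GAIN} absorbs all losses attached to active families. The inactive families lose $O(\beta(\log p)^2/R)\,\Omega$ in total, by Lemma \ref{FAMILIES}. There remain the $\gamma$ in (iii) that lie in no active family. They have norm at most $2R$. If two of them had $\det(\gamma-\gamma')=0$, then $\gamma^{-1}\gamma'$ would be unipotent, so they would lie in one family. One of them would have $|x_1-x_2-n|\ge1/2$, which gives $Y_1Y_2\ge R^{-2}/16$ and makes the family active. So Lemma \ref{ISOLATED} applies, and the claim follows.

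\medskip\noindent Step 5: As $\Delta^2<0$ and fibers meet $\Delta$ once, we may assume that $C$ is neither $\Delta$ nor a fiber. The Poincar\'e--Lelong formula on the normalization of $C$ gives $C\cdot\Delta\ll p^\epsilon R^{-1}\int_C\beta\,\Omega$. There are $p-1$ cusps, so the hyperbolic integral of $\min(Y,1)$ over $X$ is $O(p\log p)$. Hence $\int_C\beta\,\Omega\ll(a+b)p^2\log p$, and the theorem follows. \qed

\section{Points of low degree and their heights}

\subsection{An integral model}
\noindent We use the model $\XX_{/\Z}$ of $X$ that classifies generalized elliptic curves with an embedding of $\mu_p$; see \cite[\S9.3, \S12.3]{DI95}. It is smooth over $\Z$ with geometrically irreducible fibers, and it is proper over $\Z[1/p]$. The $(p-1)/2$ cusps of type $\infty$ are disjoint sections, and $\Omega^1_{\XX/\Z}(\text{cusps})\cong\omega^2$. By the $q$-expansion principle, a modular form in any number of variables with $q$-expansion over $\Z[\zeta_p]$ is a regular section over that ring. The rule $(E,P)\mapsto(E/\langle P\rangle,E[p]/\langle P\rangle)$ identifies the usual model of $X_{/\Q}$ with $\XX_\Q$.

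We write a noncuspidal point $y\in X(\OQ)$ as $(E_y,P_y)$, where $P_y$ is the image of $\zeta_p$. The divisor $T_ny$ is the sum of the quotients of $(E_y,P_y)$ by the subgroups of order $n$ not containing $P_y$, and $[a]y=(E_y,aP_y)$. We call $y$ \emph{integral} if it extends to $\XX(\overline\Z)$. This means that at every place above $p$, the stable reduction of $E_y$ is ordinary or multiplicative and $P_y$ lies in the formal group. All the operators $T_n$ and $[a]$ preserve integrality.

Let $h(y)$ be the absolute logarithmic Weil height of $j(E_y)$. For integral $y$, let $h_F(y)$ be the normalized arithmetic degree of $y^*\omega$ with the Petersson metric; up to an additive constant this is the stable Faltings height. We have $12h_F(y)=h(y)+O(\log(2+h(y)))$ \cite{Si86}, and an isogeny of degree $n$ changes the Faltings height by at most $\frac12\log n$ \cite{Fa83}.

\subsection{Choosing a point}

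\begin{lemma}\label{CHOICE}
Suppose $X$ has a noncuspidal point of degree at most $p^{3/5}$. Then it has one, $x$, of no larger degree $d$, with the following properties.
\begin{itemize}
\item[a)] The point $x$ is integral, $E_x$ has no CM, and $h(x)\gg p/d$.
\item[b)] There is a subgroup $W\subset\Q^\times/\Q^{\times2}$ of order at most $d$ such that whenever a conjugate $E_x^\sigma$ admits an isogeny to $E_x$ of degree $n$ prime to $p$, the class of $n$ lies in $W$ and determines $j(E_x^\sigma)$.
\end{itemize}
\end{lemma}
\begin{proof}
a) This holds for every noncuspidal point of degree $d\le p^{3/5}$. Such a point comes from a pair $(E,P)$ over a field $F$ of degree $d$. Over $F(E[3])$ the curve $E$ is semistable above $p$, with ramification indices at most $48d<p-1$. So $P$ does not lie in the formal group at any place above $p$. Hence the reduction is not supersingular, and $E[p]/\langle P\rangle$ lies in the formal group of $E/\langle P\rangle$. Thus $x$ is integral.

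If $j(E)$ were integral, then $E$ would have good reduction everywhere over $F(E[12])$, and \cite{HS99} would give $p\ll d\log 2d$. So $E$ has no CM, and at some place $v$ of an extension of $F$ of degree at most $2$ it is a Tate curve, with parameter $q$. Either $p\mid v(q)$, or $P\in\mu_p$ and $E/\langle P\rangle$ has parameter $q^p$. So one of these two curves has $j$-invariant of height $\gg p/d$, and hence both do.

\medskip\noindent b) We use Elkies's construction of a central curve \cite{El04}. Let $G$ be the group of $\sigma\in\operatorname{Gal}(\OQ/\Q)$ such that $E_x^\sigma$ and $E_x$ are linked by an isogeny of degree prime to $p$. For each prime $\ell\ne p$, the group $G$ acts with finite orbits on the tree of curves $\ell$-power isogenous to $E_x$. So it fixes a vertex or inverts an edge, and for almost all $\ell$ it fixes the vertex $E_x$.

In each tree choose the fixed vertex nearest to $E_x$ or, if there is none, the nearer end of the inverted edge. These choices define an isogeny of degree prime to $p$, defined over $\Q(x)$. Replace $x$ by its image. Now $\sigma\in G$ moves $E_x$ only by inverting some of the edges. The product of the corresponding primes defines a homomorphism $G\to\Q^\times/\Q^{\times2}$ whose value determines $j(E_x^\sigma)$ and which is trivial on the stabilizer of $x$. Let $W$ be its image.
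\end{proof}

\noindent \emph{For the rest of the paper we fix $x$ and $d$ as in Lemma \ref{CHOICE}.} Let $x_1,\dots,x_d$ be the conjugates of $x$, and put
\[ D=x_1+\dots+x_d,\qquad h=h(x),\qquad h_F=h_F(x),\qquad t_0=C_0\log(ph), \]
where $C_0$ is a large constant. Since $h\gg p^{2/5}$, we have $t_0=o(h)$ and $h_F\asymp h$.

Let $\PP$ be the set of points occurring in the divisors $T_n[a]x_i$ with $n\le p^2/4$. Every $y\in\PP$ is integral, has $h(y)=h+O(t_0)$, and satisfies $Y(y)\ll p^3h$ under every complex embedding.

\subsection{Intersection numbers}
\noindent Let $k_t$ be the heat kernel of $\HH$, and let $K_t$ be that of $\Gamma\backslash\HH$. At most $O(1+Y(z))$ elements of $\Gamma_0(p)$ move $z$ by a distance at most $1$, so $K_1(z,z)\ll1+Y(z)$. Selberg's bound $\lambda_1\ge3/16$ \cite{Se65} then gives
\begin{equation}\label{HEAT}
|K_t(z,w)-1/\vol|\ll e^{-3t/16}(1+Y(z))^{1/2}(1+Y(w))^{1/2}\qquad(t\ge1).
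\end{equation}
The same holds for $\Gamma_0(p)$. Put
\[ g(z,w)=2\pi\int_0^{t_0}K_t(z,w)\,dt\ge0. \]
By \eqref{HEAT}, at points with $Y\ll p^3h$ this differs by a constant plus $O(p^{-10})$ from the hyperbolic Green function $G=2\pi\int_0^\infty(K_t-1/\vol)\,dt$.

For distinct integral points $y,y'$ defined over a number field $L$, put
\[ y\cdot y'=\frac1{[L:\Q]}\Bigl(\sum_{v\nmid\infty}i_v(y,y')\log Nv+\sum_{\sigma\colon L\to\C}g(\sigma y,\sigma y')\Bigr)\ge0, \]
where $i_v$ is the intersection multiplicity on $\XX$. We extend this product bilinearly.

By the Manin--Drinfeld theorem, differences of cusps are torsion. We identify $y$ with the class of $y-\infty$ in $J(\OQ)\otimes\R$; this is compatible with Hecke operators. Let $\langle\ ,\ \rangle$ be the positive definite N\'eron--Tate pairing, normalized so that on divisors of degree zero it is minus the sum of the local N\'eron symbols \cite{Gr86}.

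\begin{prop}\label{MUMFORD}
\mbox{ }
\begin{itemize}
\item[a)] For distinct $y,y'\in\PP$ we have
\[ \langle y,y'\rangle=\frac{4h}{p^2-1}-y\cdot y'+O(t_0/p^2). \]
In particular, $\langle y,y'\rangle\ge-y\cdot y'$.
\item[b)] We have $h\gg p^2/d$.
\item[c)] We have $\langle x,x\rangle\ll h$ and
\[ \langle x,x\rangle-\sum_a x\cdot[a]x\ge2h_F-O(h/p), \]
where $a$ runs over the elements of $(\Z/p\Z)^\times/\{\pm1\}$ of order greater than $3$.
\end{itemize}
\end{prop}
\begin{proof}
Step 1: Let $c,c',c''$ denote distinct cusps of type $\infty$. Let $Y_c$ be the maximum of $Y_v$ over the $v$ representing $c$. By \eqref{HORO}, the regions $Y_c>1/p$ are disjoint punctured discs. Let $\nu_c$ be the uniform probability measure on the horocycle $Y_c=1/p$, and put
\[ g(z,c)=g(z,\nu_c)+2\pi\max(Y_c(z)-1/p,0),\qquad g(c,c')=g(\nu_c,\nu_{c'}). \]
This defines $y\cdot c$ and $c\cdot c'$.

With $G$ in place of $g$, the function $g(\cdot,y)-g(\cdot,c)$ is harmonic apart from logarithmic singularities at $y$ and $c$. Its value at $c'$ is $g(y,c')-g(c,c')$, by Jensen's formula in the disc around $c'$. So these quantities compute the archimedean N\'eron symbols. At each finite place, all our points meet the same component of a regular proper model containing $\XX$, so no vertical corrections are needed. Thus
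\begin{equation}\label{NERON}
\langle y,y'\rangle=-y\cdot y'+y\cdot c'+y'\cdot c-c\cdot c'+O(p^{-10}).
\end{equation}
Likewise $\langle y-c',c-c''\rangle=0$ gives $y\cdot c-y\cdot c''=c'\cdot c-c'\cdot c''+O(p^{-10})$. The left side has average zero over the diamond orbit of $y$. So, up to $O(p^{-10})$, the number $y\cdot c$ does not depend on $c$, and $c\cdot c'$ does not depend on $c$ or $c'$. We may therefore compute them by averaging.

\medskip\noindent Step 2: We claim that for all $z$,
\begin{equation}\label{AVERAGE}
\sum_c g(z,\nu_c)\ll t_0/p.
\end{equation}
The map $z\mapsto pz$ takes the lifts of our horocycles to $\SL_2(\Z)$-translates of the line $\mathrm{Im}\,z=1$, and it takes the measures $\nu_c$ to $1/p$ times arc length. These translates have bounded length in each unit ball. So $\sum_cK_t(z,\nu_c)\ll(1+t^{-1/2})/p$, which proves \eqref{AVERAGE}. In particular $c\cdot c'\ll t_0/p^2$.

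\medskip\noindent Step 3: For $y\in\PP$, let $h_\infty$ be the finite part of the intersection of $y$ with the cusps of type $\infty$, plus the average over embeddings of $2\pi\max_cY_c(y)$. Define $h_0$ in the same way with the cusps of type $0$. The function $j(z)$ has poles of orders $1$ and $p$ at the cusps of types $\infty$ and $0$. For $j(pz)$ the orders are reversed. The Tate uniformization and \eqref{HORO} give
\[ h_\infty+ph_0=h+O(t_0),\qquad ph_\infty+h_0=h+O(t_0). \]
So both $h_\infty$ and $h_0$ equal $h/(p+1)+O(t_0/p)$. Averaging over $c$ and using \eqref{AVERAGE}, we get
\begin{equation}\label{CUSP}
y\cdot c=\frac{2h}{p^2-1}+O(t_0/p^2).
\end{equation}
With \eqref{NERON}, this proves a).

\medskip\noindent Step 4: Since $D$ and $c$ are rational over $\Q$, we have $D\cdot c=\log m_c+\sum_ig(x_i,c)$ with $m_c\in\Z^+$. At most $d$ of the discs $Y_c>1/p$ contain some $x_i$. By \eqref{AVERAGE}, one of the other cusps has $\sum_ig(x_i,c)\ll dt_0/p^2$. For this cusp, \eqref{CUSP} gives $\log m_c\asymp dh/p^2$. Thus $m_c>1$, so $\log m_c\ge\log2$. This proves b). In particular $t_0\ll h/p$.

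\medskip\noindent Step 5: Formula \eqref{NERON} remains true for $y=y'=x$ if $x\cdot x$ is the arithmetic degree of the tangent line at $x$, with the metric induced by $g$. Since $\Omega^1(\text{cusps})\cong\omega^2$ and $h_\infty+h_0\ll h/p$, we obtain
\[ \langle x,x\rangle=2h_F-\operatorname{avg}_z\sum_{\gamma\in\Gamma\setminus\{1\}}2\pi\int_0^{t_0}k_t(z,\gamma z)\,dt+O(h/p), \]
where $z$ runs over the complex conjugates of $x$. This gives $\langle x,x\rangle\ll h$.

If $a$ has order greater than $3$, then no automorphism of a generalized elliptic curve takes a point of order $p$ to $a$ times itself. So $x\cdot[a]x$ has no finite part. Also the matrices in $\Gamma_0(p)$ inducing $[a]$ are not elliptic. Thus it is enough to bound the displayed sum with $\gamma$ running over all nontrivial, nonelliptic elements of $\Gamma_0(p)/\{\pm1\}$.

The range $t\ge1$ contributes $O(t_0+Y(z))$, by \eqref{HEAT}. The range $t\le1$ contributes $O(1+Y(z))$, because the only small displacements are those of size $\asymp|n|/Y(z)$ coming from the nearest cusp. The average of $Y(z)$ is at most $h_\infty+h_0\ll h/p$. This proves c).
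\end{proof}

\subsection{A Liouville inequality}
\noindent Let $\Phi$ be a modular form on $\Gamma^r$, of weight $\kappa$ in each variable, with $q$-expansion over $\Z[\zeta_p]$. Let $\|\Phi\|$ be the supremum of the pointwise Petersson norms of $\Phi$ and of its Galois conjugates. We assume that $\|\Phi\|$ is finite.

\begin{prop}\label{LIOUVILLE}
Suppose $\operatorname{div}\Phi\ge V\sum_\alpha Z_\alpha$, where each $Z_\alpha$ is a divisor $\{z_i\in\mathcal T_\alpha z_j\}$ on $X^r$, with $i=i(\alpha)\ne j=j(\alpha)$ and with $\mathcal T_\alpha$ a diamond operator or a $T_n$ with $n<p$. Let $y_1,\dots,y_r$ be among the points $[a]x_l$, and suppose $\Phi(y_1,\dots,y_r)\ne0$. Then
\[ V\sum_\alpha y_{i(\alpha)}\cdot\mathcal T_\alpha y_{j(\alpha)}\le r\kappa h_F+\log\|\Phi\|+O(r\kappa t_0). \]
\end{prop}
\begin{proof}
We compute the arithmetic degree $r\kappa h_F$ using the section $\Phi(y_1,\dots,y_r)$. The scheme $\XX^r_{\Z[\zeta_p]}$ is regular, so the closure of $Z_\alpha$ is a Cartier divisor. Its restriction to the surface on which only the $i$th coordinate varies contains the closure of $\mathcal T_\alpha y_j$. So the finite places contribute at least the finite part of the left side.

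At an infinite place, let $u$ be the logarithm of the Petersson norm of the corresponding conjugate of $\Phi$, viewed on $\HH^r$. It is bounded above by $\log\|\Phi\|$. The preimage of $Z_\alpha$ is a union of graphs $z_i=\gamma z_j$, with $\gamma$ an isometry. If $\nabla^2$ is the Laplacian of $\HH^r$, then
\[ \nabla^2u\ge-\frac{r\kappa}2+4\pi V\sum_{\alpha,\gamma}\delta(z_i,\gamma z_j), \]
since each graph contributes in two variables. The heat semigroup $e^{t\nabla^2}$ takes $\delta(z_i,\gamma z_j)$ to $k_{2t}(z_i,\gamma z_j)$. Running it for time $t_0/2$ gives
\[ u\le\log\|\Phi\|+\frac{r\kappa t_0}4-V\sum_\alpha g(z_i,\mathcal T_\alpha z_j). \]
Now sum over all places.
\end{proof}

\section{Intersections with Hecke translates}
\noindent In this section $y$ and $y'$ are among the points $[a]x_i$.

\subsection{A bound from the functional equation}
\noindent The Hecke algebra acts on $J(\OQ)\otimes\C$ by commuting operators that are normal for the N\'eron--Tate pairing. Its systems of eigenvalues are those of the newforms $f=\sum a_nq^n$ in $S_2(\Gamma)$. Put $\phi=1-\chi$. For $s\in\{0,1\}$ and $Z\ge p^{1+\epsilon}$ we have
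\begin{equation}\label{AFE}
\sum_n\frac{a_n}{n^s}\,\phi(n/Z)=L(f,s)+O(p^{-10}).
\end{equation}
This follows by Mellin inversion, on moving the contour far to the left and using the functional equation. Note that $L(f,0)=0$.

\begin{prop}\label{LONG}
For $1\le N\le p^{3/2}$ we have
\[ \sum_{n\le N}|\langle y,T_ny'\rangle|\ll p^\epsilon h\,(1+N^2/p^2). \]
\end{prop}
\begin{proof}
We may assume $N\ge p^{1+\epsilon}$. By \eqref{AFE} with $s=0$, the operator $\sum_n\phi(n/N)T_n$ has norm $O(p^{-10})$. So $\sum_n\phi(n/N)\langle y,T_ny'\rangle=O(h)$. This is a sum over $O(N^2)$ points $y''$, with nonnegative weights.

As there is no CM, the isogenies $E_{y'}\to E_y$ are the multiples of a single one. Those taking $P_{y'}$ to $P_y$ correspond to one residue class modulo $p$, so at most one has degree $\le2N$. Thus $y''=y$ occurs at most once, and it contributes $O(h)$. Every other point contributes $O(h/p^2)-y\cdot y''$, by Proposition \ref{MUMFORD}a). The numbers $y\cdot y''$ are nonnegative, so their weighted sum is $O(h+N^2h/p^2)$. The result follows.
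\end{proof}

\subsection{A determinant of theta functions}
\noindent Let $N\in\Z^+$, and let $k\ge4$ be even with $2k^2N<p$. We call $(y,y')$ \emph{$k$-exceptional} if there are an elliptic curve $B$, a point $Q\in B$ of order $p$, and isogenies $\alpha\colon B\to E_y$ and $\alpha'\colon B\to E_{y'}$ with
\[ \alpha(Q)=P_y,\qquad\alpha'(Q)=P_{y'},\qquad\deg\alpha\le kN,\qquad\deg\alpha'\le k. \]

\begin{prop}\label{THETA}
If $(y,y')$ is not $k$-exceptional, then $y\notin T_ny'$ for $n\le N$, and
\[ \sum_{n\le N}y\cdot T_ny'\ll h/k. \]
\end{prop}
\begin{proof}
Step 1: For even $l$ and $j\in\Z/l\Z$, put
\[ \theta_{l,j}(z,u)=\sum_{n\equiv j\ (l)}e^{2\pi i(n^2z/2l+nu)}. \]
These functions form a basis of the sections of a line bundle of degree $l$ on $\C/(\Z+z\Z)$. They transform as a Jacobi form of weight $1/2$ under a unitary representation with finite image. Put $\rho=k^2N$. For $S\subset\Z/p\Z$ with $\#S=\rho$, let
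\[ \Theta_S(z,w)=\det\bigl(\eta(z)\eta(w)\,\theta_{k,j}(z,a/p)\,\theta_{kN,j'}(w,a/p)\bigr)_{a\in S,\ (j,j')}. \]
Apart from the weight factor, an element of $\Gamma\times\Gamma$ multiplies the rows by roots of unity and acts on the columns through a finite group. So some power $\Theta_S^M$ is a modular form of weight $M\rho$ in each variable, with $q$-expansion over $\Z[\zeta_p]$. Its conjugates are the forms $\Theta_{bS}^M$.

The function $(\mathrm{Im}\,z)^{1/2}e^{-2\pi l(\mathrm{Im}\,u)^2/\mathrm{Im}\,z}\sum_j|\theta_{l,j}(z,u)|^2$ is invariant under $\SL_2(\Z)\ltimes\Z^2$. On the standard fundamental domain it is $O(l(\mathrm{Im}\,z)^{1/2})$, and there $\eta$ decays exponentially. Hadamard's inequality gives $\log\|\Theta_S^M\|\ll M\rho\log p$.

\medskip\noindent Step 2: We claim that $\Theta_S$ vanishes to order at least $\rho k/8$ along each component of $\{z\in T_nw\}$, for $n\le N$. Restrict to a small disc, with parameter $t$, transverse to the component at a general point. Over the disc we have a family of surfaces $E_z\times E_w$, with the line bundle $\LL$ of bidegree $(k,kN)$. Its sections form a free $\C\{t\}$-module of rank $\rho$.

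The central fiber contains the graph $B$ of an isogeny $E_w\to E_z$ of degree $n$. This graph passes through all the points $(a/p,a/p)$, and $\LL\cdot B=kn+kN\le2kN$. Let $\mathcal I$ be the ideal of $B$ in the total space. The conormal bundle of $B$ is an extension of $\mathcal O_B$ by $\mathcal O_B$, so $\mathcal I^i/\mathcal I^{i+1}$ is an iterated extension of $i+1$ copies of $\mathcal O_B$. Hence the sections of $\mathcal I^l\LL$ form a submodule of colength at most $\binom{l+1}2\,2kN$. Their values at the points $(a/p,a/p)$ are divisible by $t^l$. Taking $l=k/2$, we get
\[ \operatorname{ord}_t\Theta_S\ge l\rho-l(l+1)kN=\rho(k-2)/4\ge\rho k/8. \]

\medskip\noindent Step 3: We claim that $\Theta_S(y,y')\ne0$ for some $S$. Otherwise a nonzero section of $\LL$ on $E_y\times E_{y'}$ vanishes on the group $A$ generated by $Q=(P_y,P_{y'})$. Let $Z$ be its divisor, so that $Z^2=2\rho<p$.

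Suppose no component $Z_0$ of $Z$ is stable under $A$. The $p$ translates of $Z_0$ cannot all lie in $Z$, because $\LL\cdot Z<p$. So $Z_0$ meets some translate of $Z$ by $A$ properly, and $\#(Z_0\cap A)\le Z_0\cdot\LL$. Summing over $Z_0$ gives $p\le Z^2$, a contradiction.

So some component $Z_0$ is stable under $A$. It descends to the quotient by $A$, so $p\mid Z_0^2$. Also $0\le Z_0^2\le Z^2<p$. Thus $Z_0^2=0$, and $Z_0$ is a translate of an elliptic curve $B\supset A$. Intersecting $Z_0\le Z$ with the two fibers shows that the projections of $B$ have degrees at most $kN$ and $k$. They are nonconstant because $Q\in B$. So $(y,y')$ is $k$-exceptional, contrary to hypothesis.

\medskip\noindent Step 4: Distinct divisors $\{z\in T_nw\}$ with $n\le N$ have no common component, and each is reduced. Now apply Proposition \ref{LIOUVILLE} to $\Theta_S^M$.
\end{proof}

\begin{cor}\label{ELLIPTIC}
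If $a\in(\Z/p\Z)^\times/\{\pm1\}$ has order $2$ or $3$, then $x\cdot[a]x\ll hp^{-1/2}$.
\end{cor}
\begin{proof}
Take $N=1$ and $k\asymp p^{1/2}$. If $(x,[a]x)$ were $k$-exceptional, we would have $a\equiv\pm r/s$ with $1\le r^2,s^2\le k$. Then $p$ would divide one of $r^2+s^2$ and $r^2\pm rs+s^2$, which are positive and less than $p$.
\end{proof}

\subsection{Summing over conjugates}

\begin{prop}\label{SUMMED}
For every $a$ and every integer $1\le N\le p^{3/2}$ we have
\[ \sum_{n\le N}|\langle D,[a]T_nD\rangle|\ll p^\epsilon\,dh\,\Bigl(d\sqrt{N/p}+dN^2/p^2+\sqrt N\Bigr). \]
\end{prop}
\begin{proof}
If $32N\ge p$, this follows from Proposition \ref{LONG}. Suppose $32N<p$. By Galois invariance it is enough to consider the $d$ pairs $(x,y')$ with $y'=[a]x_j$.

\medskip\noindent Step 1: We claim that $O(p^\epsilon k\sqrt N)$ of these pairs are $k$-exceptional. For such a pair, the class of $\delta=\deg\alpha/\deg\alpha'$ lies in $W$ and determines $E_{y'}$. The number $\delta$ then determines $\alpha\alpha'^{-1}$ up to sign, and hence it determines $y'$.

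In lowest terms write $\delta=r_0r^2/(s_0s^2)$ with $r_0s_0$ squarefree. Then $r\le\sqrt{kN}$, $s\le\sqrt k$, and $r_0s_0<p$ represents an element of $W$. It remains to show that $O(p^\epsilon)$ squarefree integers below $p$ represent elements of $W$. Elements of $W$ are distinguished by their valuations at some set of at most $\log_2d$ primes. An integer below $p$ has $O(\log p/\log\log p)$ prime factors. The number of subsets of this size of a set with $O(\log p)$ elements is $O(p^\epsilon)$. This proves the claim.

\medskip\noindent Step 2: Let $k$ run over the powers of $2$ from $4$ up to the largest one, $k_0$, with $2k_0^2N<p$. For a pair that is not $k$-exceptional, Propositions \ref{MUMFORD}a) and \ref{THETA} give
\[ \sum_{n\le N}|\langle x,T_ny'\rangle|\ll h/k+N^2h/p^2\ll h/k. \]
So the pairs that are not $k_0$-exceptional contribute $O(dh\sqrt{N/p})$. For each $k<k_0$, the pairs that are $2k$-exceptional but not $k$-exceptional contribute $O(p^\epsilon h\sqrt N)$. The $4$-exceptional pairs contribute $O(p^\epsilon h\sqrt N)$ as well, by Proposition \ref{LONG}.
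\end{proof}

\section{The proof of Theorem \ref{MAIN}}

\subsection{A lower bound for the height of $D$}

\begin{thm}\label{LOWER}
We have $\langle D,D\rangle\gg p^{-\epsilon}\,dh\,\min(1,p^{1/2}/d)$.
\end{thm}
\begin{proof}
Let $H$ be the group of diamond operators that preserve $D$. It acts freely on the $x_i$. Put $e=d/\#H$, and number the conjugates so that $x_1,\dots,x_e$ represent the orbits. Let $I=(p-1)/(2\#H)$ be the index of $H$. By Proposition \ref{MUMFORD} and Corollary \ref{ELLIPTIC},
\begin{equation}\label{EXPAND}
\frac{\langle D,D\rangle}{\#H}\ge e\bigl(2h_F-O(hp^{-1/2})\bigr)-2\Sigma,\qquad\Sigma=\sum_{1\le i<j\le e}\ \sum_{a\in H}x_i\cdot[a]x_j.
\end{equation}
If $e=1$ we are done, so suppose $e\ge2$. With a large constant $C_2$, put
\[ k=20e,\qquad m=\Bigl\lceil C_2\sqrt{ed(\log p)/p}\,\Bigr\rceil. \]
Then $m\le\lceil\sqrt e\,\rceil\le e$. Let $\mathcal V$ be the space of cusp forms $F(z,w)$ of weight $(10,10)$ that are $H$-invariant in each variable and vanish to order at least $k$ along $\Delta$. On forms of weight $\kappa$ let $\vartheta=12q\,\frac d{dq}-\kappa E_2$. This operator raises the weight by $2$, commutes with $\SL_2(\Z)$ and preserves integrality of $q$-expansions.

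\medskip\noindent Step 1: We show that $\mathcal V$ has a basis that is small on average. The $H$-invariant cusp forms of weight $10$ are spanned by newforms $f$, since there are none of level one. So they have a basis $f_1,f_2,\dots$ chosen from the forms $\sum_fa_n(f)f$ with $n\le p^2$. These forms and their diamond translates have integer coefficients.

By Atkin--Lehner theory, an $\SL_2(\Z)$-translate of a newform $f$ is a constant of modulus one times $f(z)$ or $p^{-5}\bar f((z+j)/p)$, where $\bar f$ is the conjugate newform. So it is $O(p^{O(1)}e^{-\mathrm{Im}\,z/p})$ for $\mathrm{Im}\,z\ge1/2$. Cauchy's estimates now give
\begin{equation}\label{SUP}
\|\vartheta^\alpha[b]f_n\|\le p^{O(\alpha+1)}\qquad(0\le\alpha\le p).
\end{equation}

The form $\sum c_{nn'}f_n(z)f_{n'}(w)$ lies in $\mathcal V$ if and only if $\sum c_{nn'}f_n\vartheta^lf_{n'}=0$ for all $l<k$. By Sturm's bound this amounts to $O(k^2pI)$ linear equations in the $c_{nn'}$. By \eqref{SUP}, their coefficients are integers of size $p^{O(k)}$. The Bombieri--Vaaler form of Siegel's lemma \cite{BV83} says that the kernel of an integer matrix $A$ with independent rows has a basis of integer vectors whose sup norms have product at most $\sqrt{\det AA^t}$. So $\mathcal V$ has a basis $F_1,F_2,\dots$ with integer coefficient vectors $c^{(s)}$ such that
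\begin{equation}\label{SIEGEL}
\sum_s\log\|c^{(s)}\|_\infty\ll k^3pI\log p.
\end{equation}

\medskip\noindent Step 2: Let $b$ run over coset representatives for $H$, let $i\ne j$ run over $\{1,\dots,e\}$, and let $0\le\alpha,\alpha'<m$. We claim that the $\rho=Ie(e-1)m^2$ functionals
\begin{equation}\label{JETS}
F\longmapsto(\vartheta_z^\alpha\vartheta_w^{\alpha'}F)([b]x_i,[b]x_j)
\end{equation}
are linearly independent on $\mathcal V$.

The points $([b]x_i,[b]x_j)$ have distinct free $H\times H$-orbits. Let $Z$ be the union of these orbits. It misses the graphs $\Delta_a$ of the operators $[a]$ with $a\in H$. Let $\pi$ be the blow-up of $X\times X$ along $Z$, with exceptional divisor $\mathcal E$. Put $\Pi=\omega\boxtimes\omega$.

Since $k\#H=20d\le20p^{3/5}$, Theorem \ref{DIAG} shows that $\Pi-k\sum_{a\in H}\Delta_a$ is nef. Next, $Z\subset D'\times D'$, where $D'$ is the union of the diamond translates of $D$. We have $\#D'=e(p-1)/2$, so $2m\#D'\le\deg\omega$. For any curve, the sum of its multiplicities at the points of $Z$ is at most its intersection number with $D'\times X+X\times D'$. So $\pi^*\Pi-2m\mathcal E$ is nef.

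It follows that $\pi^*(8\Pi-k\sum\Delta_a)-2m\mathcal E$ is big and nef. By the Kawamata--Viehweg vanishing theorem, the sections of $K_{X\times X}+8\Pi-k\sum\Delta_a$ realize arbitrary jets of order $2m-2$ at the points of $Z$. These sections are cusp forms of weight $(10,10)$. Averaging over $H\times H$ proves the claim.

\medskip\noindent Step 3: Choose $\rho$ of the $F_s$ on which the functionals \eqref{JETS} remain independent, and put
\[ \Phi(z_1,\dots,z_e)=\det\bigl((\vartheta_z^\alpha\vartheta_w^{\alpha'}F_s)([b]z_i,[b]z_j)\bigr)_{(b,i,j,\alpha,\alpha'),\ s}. \]
Then $\Phi(x_1,\dots,x_e)\ne0$. The form $\Phi$ has integer coefficients, is $H$-invariant in each variable, and has weight
\[ \kappa=2Im^2(e-1)(m+9) \]
in each variable. By \eqref{SUP} and \eqref{SIEGEL}, we have $\log\|\Phi\|\ll(k^3pI+\rho m)\log p$.

We bound the order of vanishing of $\Phi$ along $z_i=z_j$ by grouping rows. Fix $b$, an index $l\ne i,j$, and $\alpha'$. The $2m$ rows belonging to the pairs $(i,l)$ and $(j,l)$ are triangular combinations of the derivatives of order less than $m$ of one vector-valued function, taken at $z_i$ and at $z_j$. As for a confluent Vandermonde determinant, their exterior product is divisible by $(z_i-z_j)^{m^2}$. The same holds for the pairs $(l,i)$ and $(l,j)$. Each row belonging to $(i,j)$ or $(j,i)$ is divisible by $(z_i-z_j)^{k-\alpha-\alpha'}$. So the order is at least
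\[ V=2Im^2\bigl((e-2)m+k-m+1\bigr). \]
By $H$-invariance, the same bound holds along $z_i=[a]z_j$ for each $a\in H$.

\medskip\noindent Step 4: We have $V-\kappa=2Im^2(11e-2m+10)\ge18Iem^2$ and $V\le42Iem^3$. So $\kappa/V\le1-3/(7m)$. Also $V\ge\kappa\gg Iem^3$. Proposition \ref{LIOUVILLE} now gives
\[ \Sigma\le\Bigl(1-\frac3{7m}\Bigr)eh_F+O\Bigl(\frac{e^2p\log p}{m^3}+et_0\Bigr). \]
Inserting this in \eqref{EXPAND}, we get
\[ \frac{\langle D,D\rangle}d\ge\frac{6h_F}{7m}-O\Bigl(\frac{ep\log p}{m^3}+\frac h{p^{1/2}}\Bigr). \]
By the choice of $m$ and Proposition \ref{MUMFORD}b),
\[ \frac{ep\log p}{m^3}\le\frac{p^2}{C_2^2\,dm}\ll\frac h{C_2^2\,m}. \]
Also $m=o(p^{1/2})$. So for $C_2$ large we have $\langle D,D\rangle\gg dh/m$. Finally, $m\ll1+dp^{-1/2+\epsilon}$.
\end{proof}

\subsection{An upper bound for the height of $D$}

\begin{thm}\label{UPPER}
We have $\langle D,D\rangle\ll p^\epsilon\,dh\,(dp^{-2/3}+p^{-1/6})$.
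\end{thm}
\begin{proof}
Step 1: By Kato's theorem \cite[Cor.\ 14.3]{Ka04}, the factor of $J$ attached to a newform $f$ with $L(f,1)\ne0$ has finitely many rational points. Since $D$ is rational over $\Q$, it lies in the sum of the eigenspaces for which $L(f,1)=0$. Put $Z=p^{1+\epsilon}$, $Q=p^{1/3}$ and
\[ L=\sum_n\phi(n/Z)\frac{T_n}n,\qquad M=\sum_{k\le Q}\mu(k)\sum_{mr=k}\mu(r)\frac{[r]T_m}{mr}. \]
By \eqref{AFE} with $s=1$, the operator $L$ has norm $O(p^{-10})$ on these eigenspaces. The operator $M$ has norm $O(p)$. Hence
\begin{equation}\label{KILL}
|\langle D,MLD\rangle|\le\tfrac12\langle D,D\rangle.
\end{equation}

\medskip\noindent Step 2: We claim that
\begin{equation}\label{MOLLIFIED}
ML=1+\sum_{u\le Q}\ \sum_{Q<l\le2ZQ}\frac{c(u,l)}{ul}\,[u]T_l,\qquad c(u,l)\ll p^\epsilon.
\end{equation}
For squarefree $k<p$, the Euler product of $\sum T_nn^{-s}$ gives
\[ \prod_{\ell\mid k}\bigl(T_\ell\ell^{-s}-[\ell]\ell^{1-2s}\bigr)\sum_nT_nn^{-s}=\sum_{k\mid l}T_ll^{-s}. \]
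Write out the product $ML$, and split $\phi(n/Z)$ as the sum of $\phi(mr^2n/Z)$ and a remainder. By the identity above, the first parts add up to
\[ \sum_l\phi(l/Z)\frac{T_l}l\sum_{k\mid l,\ k\le Q}\mu(k). \]
The inner sum is $1$ for $l=1$, vanishes for $1<l\le Q$, and is always $O(p^\epsilon)$.

The remainders are bounded multiples of $[r]T_mT_n/(mrn)$ with $Z/(mr^2)<n<2Z$. We have $T_mT_n=\sum_{t\mid(m,n)}t[t]T_{mn/t^2}$. Putting $u=rt$ and $l=mn/t^2$, we get terms $[u]T_l/(ul)$ with $u\le Q$ and $Q\le Z/u^2<l\le2ZQ$. Each pair $(u,l)$ arises $O(p^\epsilon)$ times, because $r\mid u$ and $(m/t)\mid l$. This proves \eqref{MOLLIFIED}.

\medskip\noindent Step 3: Combine \eqref{KILL} with \eqref{MOLLIFIED}, divide the range of $l$ into dyadic intervals, and apply Proposition \ref{SUMMED}. We get
\[ \langle D,D\rangle\ll p^\epsilon\,dh\max_{Q\le N\le4ZQ}\Bigl(\frac d{\sqrt{Np}}+\frac{dN}{p^2}+\frac1{\sqrt N}\Bigr)\ll p^\epsilon\,dh\,\bigl(dp^{-2/3}+p^{-1/6}\bigr).\qedhere \]
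\end{proof}

\subsection{Conclusion}
\noindent Fix a small $\delta>0$, and suppose that $X_1(p)$ has a noncuspidal point of degree at most $p^{7/12-\delta}$. Since $7/12<3/5$, Lemma \ref{CHOICE} provides a point $x$ of degree $d\le p^{7/12-\delta}$. Theorems \ref{LOWER} and \ref{UPPER} give
\[ p^{-1/12+\delta-\epsilon}\ll\frac{\langle D,D\rangle}{dh}\ll p^{-1/12-\delta+\epsilon}. \]
Taking $\epsilon<\delta$, we see that $p$ is bounded effectively in terms of $\delta$. This proves Theorem \ref{MAIN}. \qed

\begin{thebibliography}{DKSS23}
\bibitem[BG24]{BG24} A. Bourdon and T. Genao, \emph{Uniform polynomial bounds on torsion from rational geometric isogeny classes}, arXiv:2409.08214.
\bibitem[Bo90]{Bo90} E. Bombieri, \emph{The Mordell conjecture revisited}, Ann. Scuola Norm. Sup. Pisa 17 (1990).
\bibitem[BP11]{BP11} Yu. Bilu and P. Parent, \emph{Serre's uniformity problem in the split Cartan case}, Ann. of Math. 173 (2011).
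\bibitem[BT16]{BT16} B. Bakker and J. Tsimerman, \emph{$p$-torsion monodromy representations of elliptic curves over geometric function fields}, Ann. of Math. 184 (2016).
\bibitem[BT18]{BT18} B. Bakker and J. Tsimerman, \emph{The geometric torsion conjecture for abelian varieties with real multiplication}, J. Differential Geom. 109 (2018).
\bibitem[BV83]{BV83} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma}, Invent. Math. 73 (1983).
\bibitem[CCS13]{CCS13} P. L. Clark, B. Cook and J. Stankewicz, \emph{Torsion points on elliptic curves with complex multiplication}, Int. J. Number Theory 9 (2013).
\bibitem[CMP18]{CMP18} P. L. Clark, M. Milosevic and P. Pollack, \emph{Typically bounding torsion}, J. Number Theory 192 (2018).
\bibitem[CP17]{CP17} P. L. Clark and P. Pollack, \emph{The truth about torsion in the CM case, II}, Q. J. Math. 68 (2017).
\bibitem[CP18]{CP18} P. L. Clark and P. Pollack, \emph{Pursuing polynomial bounds on torsion}, Israel J. Math. 227 (2018).
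\bibitem[DI95]{DI95} F. Diamond and J. Im, \emph{Modular forms and modular curves}, in Seminar on Fermat's Last Theorem, CMS Conf. Proc. 17, 1995.
\bibitem[DKSS23]{DKSS23} M. Derickx, S. Kamienny, W. Stein and M. Stoll, \emph{Torsion points on elliptic curves over number fields of small degree}, Algebra Number Theory 17 (2023).
\bibitem[El04]{El04} N. Elkies, \emph{On elliptic $K$-curves}, in Modular Curves and Abelian Varieties, Progr. Math. 224, 2004.
\bibitem[Fa83]{Fa83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[Ge24]{Ge24} T. Genao, \emph{Polynomial bounds on torsion from a fixed geometric isogeny class of elliptic curves}, arXiv:2210.10177.
\bibitem[Gr86]{Gr86} B. Gross, \emph{Local heights on curves}, in Arithmetic Geometry, Springer, 1986.
\bibitem[HS99]{HS99} M. Hindry and J. Silverman, \emph{Sur le nombre de points de torsion rationnels sur une courbe elliptique}, C. R. Acad. Sci. Paris 329 (1999).
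\bibitem[HT12]{HT12} J.-M. Hwang and W.-K. To, \emph{Injectivity radius and gonality of a compact Riemann surface}, Amer. J. Math. 134 (2012).
\bibitem[Ka04]{Ka04} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem[La94]{La94} M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. 66 (1994).
\bibitem[Me96]{Me96} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. 124 (1996).
\bibitem[MW90]{MW90} D. Masser and G. W\"ustholz, \emph{Estimating isogenies on elliptic curves}, Invent. Math. 100 (1990).
\bibitem[Pa99]{Pa99} P. Parent, \emph{Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres}, J. Reine Angew. Math. 506 (1999).
\bibitem[Pa18]{Pa18} P. Parent, \emph{Heights on squares of modular curves}, with an appendix by P. Autissier, Algebra Number Theory 12 (2018).
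\bibitem[Se65]{Se65} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8, 1965.
\bibitem[Si86]{Si86} J. Silverman, \emph{Heights and elliptic curves}, in Arithmetic Geometry, Springer, 1986.
\bibitem[Va00]{Va00} J. VanderKam, \emph{Linear independence of Hecke operators in the homology of $X_0(N)$}, J. London Math. Soc. 61 (2000).
\bibitem[VW95]{VW95} R. C. Vaughan and T. D. Wooley, \emph{Further improvements in Waring's problem}, Acta Math. 174 (1995).
\bibitem[Ya26]{Ya26} J. W. Yap, \emph{A new proof of Merel's uniform boundedness theorem}, arXiv:2611.39721.
\end{thebibliography}

\end{document}
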